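# Generic Torelli for I-surfaces and Horikawa surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generic global Torelli theorem for minimal surfaces of general type with $K^2=1$, $p_g=2$, and for every component of the moduli spaces on the Noether line $K^2=2p_g-4$. A very general such surface is determined even by its unpolarized rational transcendental Hodge structure. The proof uses a cubic form built from the second derivatives of the periods. For a fibred surface this form is a sum of cubes indexed by the nodes of the fibres, and we recover the surface from the summands.

## 1. Introduction

We work over $\mathbb C$. An *I-surface* is a minimal surface of general type with $K^2=1$ and $p_g=2$. Its canonical model is a hypersurface of degree 10 in $\mathbb P(1,1,2,5)$, and the moduli space is irreducible of dimension 28 [H2]. A *Horikawa surface* is a minimal surface of general type with $K^2=2p_g-4$ [H1].

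The stable degenerations of these surfaces have been studied intensively, for example in [CFPR1, CFPR2, RR, AEHK]. One motivation is the Torelli problem: does the Hodge structure on $H^2$ determine the surface?

### Previous results

- Infinitesimal Torelli holds for I-surfaces with ample canonical bundle (Usui [U]).
- Pearlstein and Zhang [PZ] proved a generic Torelli theorem for the eigenperiods of a 16-dimensional family of I-surfaces, the bidouble covers of the plane.
- Friedman and Griffiths [FG] set out a program for proving a Torelli theorem for I-surfaces by degeneration, and proved one for a boundary stratum. Their program needs a properness statement. They note that the required classification of non-Gorenstein degenerations seems out of reach. Stable I-surfaces of index two are classified in [CFPR2].
- Akaike, Enokizono, Hattori and Koto [AEHK] propose their classification of normal stable Horikawa surfaces as a first step in the same approach for Horikawa surfaces.
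- Saito [S] and Donagi–Tu [DT] proved generic Torelli for various weighted hypersurfaces by first-order ("variational") methods. I-surfaces are not covered, and Hayashi [Ha] reported a counterexample to variational Torelli among them.

### New results

Let $\mathfrak M$ be the moduli space of I-surfaces, or of Horikawa surfaces with a fixed $p_g\ge3$. Write $H^2_{\rm tr}(X,\mathbb Q)$ for the orthogonal complement of the Néron–Severi group.

**Theorem A.** *Let $M$ be any irreducible component of $\mathfrak M$.*

1. *There is a dense Zariski open subset $M'\subset M$ with the following property. If $[X]\in M'$, $[Y]\in\mathfrak M$, and the lattices $K_X^\perp\subset H^2(X,\mathbb Z)$ and $K_Y^\perp\subset H^2(Y,\mathbb Z)$ are Hodge isometric, then $X\cong Y$.*
2. *If $[X]\in M$ is very general, $[Y]\in\mathfrak M$, and $H^2_{\rm tr}(X,\mathbb Q)\cong H^2_{\rm tr}(Y,\mathbb Q)$ as Hodge structures, then $X\cong Y$.*

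Thus the period map has degree one onto its image, even modulo the full isometry group of the lattice. In both parts $Y$ is arbitrary and may lie in another component. In (2) the isomorphism need not respect the cup product. We do not claim injectivity at every point of $M$.

Two of the infinitely many components consist of double planes. These are within the scope of the older Jacobian ring methods, and I claim no priority for them. To my knowledge all the other cases are new.

The proof needs no compactification. For an I-surface $z^2=f(x,y)$, the second derivatives of the periods determine the following cubic form in the variation $\xi$ of $f$:
$$\xi\longmapsto\sum_{p:\ f(p)=f_y(p)=0}\frac{\xi(p)^3}{f_x(p)^3f_{yy}(p)}.$$
This is a sum of 40 cubes of linear forms which span a space of dimension 31. By Kruskal's theorem the summands are unique, and we show that they determine the surface. The formula is a special case of Theorem B below, which holds for arbitrary Lefschetz fibrations.

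The passage from local isomorphisms of variations of Hodge structure to generic Torelli follows Cox–Donagi–Tu [CDT] and Voisin [V]. Theorem B is analogous to Rauch's variational formula for curves and to the residue formula for the Donagi–Markman cubic [B]. Shepherd-Barron [SB] used rank-one tensors attached to ramification points to prove generic Torelli for elliptic surfaces.

## 2. The period cubic

Let $\mathcal X\to T$ be a smooth proper holomorphic family of projective surfaces over a complex manifold. Trivialize $H^2(X_t,\mathbb C)$ locally by the Gauss–Manin connection, and let $\langle\ ,\ \rangle$ be the cup product.

Let $\alpha,\beta$ be holomorphic sections of the bundle $H^{2,0}(X_t)$. For a tangent vector $\xi$, choose a holomorphic arc with velocity $\xi$, denote derivatives along it by dots, and put
$$Q(\alpha,\beta)(\xi)=\langle\dot\alpha,\dot\beta\rangle,\qquad C(\alpha,\beta)(\xi)=\langle\dot\alpha,\ddot\beta\rangle-\langle\ddot\alpha,\dot\beta\rangle .$$

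Griffiths transversality gives $\langle\alpha,\partial_j\beta\rangle=0$. Hence $Q$ is $\mathcal O_T$-bilinear, and $\langle\partial_i\alpha,\partial_j\beta\rangle=-\langle\alpha,\partial_i\partial_j\beta\rangle$ is symmetric in $i,j$. By this symmetry, the terms of $C$ involving the acceleration of the arc cancel. So $C(\alpha,\beta)$ is a well-defined cubic form on each tangent space of $T$.

The form $Q$ is the usual Yukawa coupling. Neither $Q$ nor $C$ changes if we blow up a section of the family.

Now suppose $u:\mathcal X\to\mathbb P^1$ is holomorphic, and that the critical points $p_1(t),\dots,p_\delta(t)$ of $u|_{X_t}$ are nondegenerate and do not lie over $\infty$. Let $u_r(t)$ be the critical values. By the Morse lemma with parameters, there are fibre coordinates near $p_r$ in which
$$u=u_r(t)+\tfrac12(z_1^2+z_2^2).$$
For $\alpha=a\,dz_1\wedge dz_2$ put $\epsilon_r(\alpha)=a(p_r)$. The functional $\epsilon_r$ is well defined up to sign.

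**Theorem B.** *In this situation,*
$$Q(\alpha,\beta)=-4\pi^2\sum_{r=1}^\delta\epsilon_r(\alpha)\epsilon_r(\beta)\,(du_r)^2 .$$
*If $\omega$ and $u\omega$ are both holomorphic relative 2-forms, then*
$$C(\omega,u\omega)=-4\pi^2\sum_{r=1}^\delta\epsilon_r(\omega)^2\,(du_r)^3 .$$

*Proof.* We may assume that $T$ is a small disc with coordinate $t$. Let $v$ be a $C^\infty$ vector field of type $(1,0)$ on $\mathcal X$ with $v(t)=1$. The Lie derivative $D$ along $v$ acts on $C^\infty$ relative forms, that is, forms modulo $dt$ and $d\bar t$. It is a derivation, commutes with $d$, and induces the Gauss–Manin derivative $\partial/\partial t$.

In local coordinates write $v=\partial_t+v_1\partial_{z_1}+v_2\partial_{z_2}$, $\alpha=a\,dz_1\wedge dz_2$ and $\beta=b\,dz_1\wedge dz_2$. Then $D\alpha$ is the sum of a $(2,0)$-form and $a(\bar\partial v_1\wedge dz_2+dz_1\wedge\bar\partial v_2)$. Therefore
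$$D\alpha\wedge D\beta=-8\,ab\,\det(\partial v_i/\partial\bar z_j)\;d\mathrm{vol},\tag{1}$$
where $d\mathrm{vol}$ is the Euclidean volume form.

*Choice of $v$.* Take disjoint Morse coordinate balls $|z|<2\eta$ around the $p_r$, and put $s=|z|^2$. Let $\rho(s)$ be a smooth function, equal to $0$ near $0$ and to $1$ for $s\ge\eta^2$. On the $r$-th ball take
$$v_i=-\dot u_r\,\frac{\rho(s)}{s}\,\bar z_i .$$
Then $\psi:=v(u)=\dot u_r(1-\rho)$, which vanishes for $|z|\ge\eta$.

Away from the critical points, $(t,u)$ is a submersion to $T\times\mathbb P^1$, so $(\partial_t,0)$ has a lift of type $(1,0)$. Patch this lift with the local fields in the shells $\eta<|z|<2\eta$. We obtain a global $v$, given by the formula above on the balls $|z|\le\eta$, with $du(v)=0$ outside them.

*The quadratic formula.* Outside these balls, applying $D$ to $du\wedge\alpha=0$ gives $du\wedge D\alpha=0$. (Near $u=\infty$ use $1/u$.) Since $du\ne0$ there, both $D\alpha$ and $D\beta$ are divisible by $du$. Hence $D\alpha\wedge D\beta=0$.

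On the $r$-th ball, put $h=\rho/s$. Then
$$\det(\partial v_i/\partial\bar z_j)=\dot u_r^2\det(h\delta_{ij}+h'\bar z_iz_j)=\dot u_r^2\,h\,(h+sh')=\dot u_r^2\,\rho\rho'/s .$$
The holomorphic function $ab$ has mean $\epsilon_r(\alpha)\epsilon_r(\beta)$ on each sphere, and the ball $|z|^2\le s$ has volume $\pi^2s^2/2$. By (1), this ball contributes to $\int D\alpha\wedge D\beta$ the amount
$$-8\pi^2\epsilon_r(\alpha)\epsilon_r(\beta)\,\dot u_r^2\int\rho\rho'\,ds=-4\pi^2\epsilon_r(\alpha)\epsilon_r(\beta)\,\dot u_r^2 .$$

*The cubic formula.* Away from the fibre over $\infty$,
$$D(u\omega)=uD\omega+\psi\omega,\qquad D^2(u\omega)=uD^2\omega+2\psi D\omega+v(\psi)\omega .$$
Differentiating $\omega\wedge\omega=0$ twice gives $\omega\wedge D\omega=0$ and $\omega\wedge D^2\omega=-D\omega\wedge D\omega$. Hence
$$D\omega\wedge D^2(u\omega)-D^2\omega\wedge D(u\omega)=3\psi\,D\omega\wedge D\omega .$$
The integral of the left side is $C(\omega,u\omega)(\partial_t)$. The right side is supported in the balls, and the $r$-th ball contributes
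$$-24\pi^2\epsilon_r(\omega)^2\dot u_r^3\int(1-\rho)\rho\rho'\,ds=-4\pi^2\epsilon_r(\omega)^2\dot u_r^3 .\qquad\square$$

Let $I_2(X)$ be the kernel of $\mathrm{Sym}^2H^0(K_X)\to H^0(2K_X)$. Formula (1) holds in any family, with or without a fibration, and it depends only on the product $ab$. Viewing $Q$ as a linear map on $\mathrm{Sym}^2H^0(K_X)$, we recover the classical inclusion
$$I_2(X)\subset\ker Q.\tag{2}$$

To extract the summands in Theorem B we use the following lemma.

**Lemma 1.** *Let $\ell_1,\dots,\ell_\delta$ be linear forms, any $m$ of which are linearly independent, where $m\le\delta$ and $3m\ge2\delta+2$.*

(a) *The squares $\ell_r^2$ are linearly independent.*

(b) *Suppose $\sum_{r=1}^\delta c_r\ell_r^3=\sum_{r=1}^\delta c'_r\ell_r'^{\,3}$, with all $c_r\neq0$ and with arbitrary scalars $c'_r$ and linear forms $\ell'_r$. Then, after renumbering, $c_r\ell_r^3=c'_r\ell_r'^{\,3}$ for all $r$.*

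*Proof.* (a) Fix $r$. Since $\delta-1\le2(m-1)$, the other forms can be split into two sets of at most $m-1$ elements. For each set choose a vector killed by that set but not by $\ell_r$. On this pair of vectors, the bilinear form $\ell_j\otimes\ell_j$ is nonzero only for $j=r$.

(b) Kruskal's theorem [K] concerns a tensor $\sum_{r=1}^\delta a_r^{(1)}\otimes a_r^{(2)}\otimes a_r^{(3)}$ in which any $k_i$ of the vectors $a_r^{(i)}$ are independent. It says that if $k_1+k_2+k_3\ge2\delta+2$, then this is, up to order, the only expression of the tensor as a sum of at most $\delta$ nonzero decomposable tensors. Apply it with $k_i=m$. $\square$

## 3. The families

Let $x:\mathbb F_e\to\mathbb P^1$ be a Hirzebruch surface. Let $F$ be the fibre class, $\sigma_\infty$ a section of square $-e$, and $\sigma=\sigma_\infty+eF$. The canonical class is $K=-2\sigma+(e-2)F$.

The complement of $\sigma_\infty$ and the fibre $x=\infty$ is $\mathbb C^2$, with coordinates $x,y$. In these coordinates
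$$H^0(n\sigma+bF)=S(n,b):=\Big\{\sum_{j=0}^na_j(x)y^j:\ \deg a_j\le b+(n-j)e\Big\}.$$

Fix $(n,e,b)$ from the following table and put $S=S(n,b)$. The numbers $\delta$ and $m$ are explained below.

| Type | $(n,e,b)$ | $p_g$ | $\delta$ | $m$ |
|---|---|---|---|---|
| I | $(5,2,0)$ | $2$ | $40$ | $31$ |
| II | $(5,e,0)$, $e\ge6$ even | $2e-2$ | $20e$ | $14e+3$ |
| III | $(6,0,b)$, $b\ge6$ even | $b-2$ | $10b$ | $7b+3$ |
| IV | $(6,1,b)$, $b\ge4$ even | $b+1$ | $10b+30$ | $7b+24$ |
| V | $(8,1,0)$ | $3$ | $56$ | $41$ |
| V | $(10,1,0)$ | $6$ | $90$ | $62$ |

In every row, $3m\ge2\delta+2$.

Let $f\in S$ define a smooth curve $B=B_f$. This curve is nef and big, hence connected and irreducible. Let $\tilde X_f$ be the double cover $z^2=f$ of $\mathbb F_e$. It is branched along $B$ if $n$ is even, and along the disjoint union $B\sqcup\sigma_\infty$ if $n=5$.

Let $X_f$ be its minimal model. In types II–IV, $X_f=\tilde X_f$. In types I and V one contracts the $(-1)$-curves over $\sigma_\infty$, obtaining a hypersurface in $\mathbb P(1,1,2,5)$ and a double plane respectively. Put $\Sigma=\mathbb F_e$ in types I–IV and $\Sigma=\mathbb P^2$ in type V.

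Let $A$ be $K$ plus half the branch class, and let $R=H^0(\mathbb F_e,A)$, regarded as a space of polynomials. Then
$$H^0(K_{X_f})=R\,\omega,\qquad\omega=dx\wedge dy/z .$$
In type I, $R=\langle1,x\rangle$. In types II, III and IV, $R$ is $S(1,\frac e2-2)$, $S(1,\frac b2-2)$ and $S(1,\frac b2-1)$ respectively. In type V it consists of the polynomials of total degree at most $\frac n2-3$. So in types II–V we have $1,x,y\in R$, and $R$ embeds $\Sigma$ as the canonical image of $X_f$.

We use the following parts of Horikawa's classification [H1, H2]; see also the summary in [RR].

- **(H1)** The moduli space of I-surfaces is irreducible, and the surfaces of type I are dense in it. The irreducible components of the moduli spaces of Horikawa surfaces are the closures of the families II–V.
- **(H2)** The canonical image of any Horikawa surface is a surface of minimal degree, and so is cut out by quadrics (possibly none). If it is projectively equivalent to the canonical image in one of the families II–V, then the surface lies in the closure of that family.

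### The critical points

The ramification divisor $Z=Z_f$ of $x:B\to\mathbb P^1$ has class $(K+B+2F)|_B$. Its degree is
$$\delta=(n-1)(ne+2b).$$

Let $U\subset S$ be the Zariski open set where $B$ is smooth and $Z$ consists of $\delta$ distinct points $p_1,\dots,p_\delta$ of $\mathbb C^2$. It is nonempty, for three reasons:

- A general $B$ is smooth and transverse to the fibre at infinity.
- For general $f$, the coefficients $a_n$ and $a_{n-1}$ have no common zero, so $Z$ misses $\sigma_\infty$.
- The equations $f=f_y=f_{yy}=0$ impose three independent conditions at each point of $\mathbb C^2$.

For $(n,e,b)=(6,0,6)$ we shrink $U$ so that it is invariant under exchanging $x$ and $y$.

For $f\in U$, the critical points of $u=x:\tilde X_f\to\mathbb P^1$ are the points over the $p_r$. They are nondegenerate, with critical values $u_r=x(p_r)$. The form $\omega$ has no zeros over $\mathbb C^2$, so
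$$\epsilon_r(\omega)\ne0,\qquad\epsilon_r(h\omega)=h(p_r)\,\epsilon_r(\omega)\quad(h\in R).\tag{3}$$
Explicitly, $\epsilon_r(\omega)^2=-2/f_{yy}(p_r)$. Differentiating $f(p_r)=0$ and using $f_y(p_r)=0$ gives
$$du_r(\xi)=-\xi(p_r)/f_x(p_r)\qquad(\xi\in S=T_fU).\tag{4}$$

**Lemma 2.** *Let $f,f'\in U$.*

(a) *No nonzero section of $2A$ vanishes on $Z_f$.*

(b) *The forms $du_1,\dots,du_\delta$ on $T_fU$ span a space of dimension $m$.*

(c) *If $Z_f=Z_{f'}$, then $B_f=B_{f'}$.*

*Proof.* (a) Since $2A\cdot F<n$, a nonzero section of $2A$ does not vanish identically on $B$. Since $K\cdot B=-ne-2b-2n<0$, we have
$$2A\cdot B=(2K+B)\cdot B<(K+B+2F)\cdot B=\delta .$$

(b) By (4), the common kernel of the $du_r$ consists of the elements of $S$ vanishing on $Z$. The restriction $S\to H^0(\mathcal O_B(B))$ is surjective with kernel $\mathbb Cf$. Moreover $\mathcal O_B(B)(-Z)\cong\mathcal O_B(2\sigma-eF)$.

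The class $B-(2\sigma-eF)=(n-2)\sigma+(b+e)F$ is ample. By Kodaira vanishing, $h^0(\mathcal O_B(2\sigma-eF))=\dim S(2,-e)$, which is $e+2$ for $e>0$ and $3$ for $e=0$. So the span has dimension
$$(n+1)(b+1)+\tfrac12en(n+1)-1-\dim S(2,-e).$$
This is the number $m$ in the table.

(c) Both curves are tangent to the ruling at each of the $\delta$ points. If they were distinct, we would have $B^2\ge2\delta$. But $B^2=n(ne+2b)<2\delta$. $\square$

**Lemma 3.** *On a dense Zariski open set $U^\circ\subset U$, any $m$ of the forms $du_r$ are linearly independent.*

*Proof.* The condition is Zariski open, so one example suffices.

Take $f$ general. Then $f_y$ is general in $S(n-1,b)$, so the curve $\Pi=\{f_y=0\}\subset\mathbb C^2$ is irreducible by Bertini's theorem. Put $d=b+ne$ and consider the map
$$(1:x:\dots:x^d:f):\Pi\to\mathbb P^{d+1}.$$
It is birational onto its image, because for general $x_0$ the polynomial $f(x_0,y)$ has $n-1$ distinct critical values.

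For a general polynomial $a(x)$ of degree at most $d$, we have $f+a\in U$ and
$$Z_{f+a}=\Pi\cap\{f+a=0\}.$$
Thus $Z_{f+a}$ is identified with a general hyperplane section of an irreducible projective curve. By the uniform position theorem [ACGH, Ch. III, §1], the monodromy on its points is the full symmetric group.

It follows that the pairs consisting of a general $a$ and an ordered $m$-tuple of distinct points of $Z_{f+a}$ form an irreducible variety, finite over an open set of polynomials $a$. The tuples imposing independent conditions on $S$ form an open subset, which is nonempty by Lemma 2(b). Its complement therefore does not dominate the space of polynomials $a$. By (4), $f+a$ is the required example for general $a$. $\square$

For $f\in U^\circ$, Lemma 1 applies to the $du_r$. By Theorem B, Lemma 1(a) and (3), an element of $\mathrm{Sym}^2R$ lies in $\ker Q$ exactly when its image in $H^0(2A)$ vanishes on $Z_f$. Lemma 2(a) then gives
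$$\ker Q=I_2(X_f)\qquad(f\in U^\circ).\tag{5}$$

### Recovering an I-surface from its critical values

In type I the canonical map sees only the coordinate $x$. The next lemma recovers $y$. Put
$$N_f=\Big\{\nu\in\mathbb C^{40}:\ \sum_r\nu_r\,du_r=0\text{ on }T_fU\Big\}.$$
By Lemma 2(b), $\dim N_f=9$.

**Lemma 4.** *Let $f,f'\in U$ be of type I. Suppose their critical points can be numbered so that $x(p_r)=x(p'_r)$ for all $r$ and $N_f=N_{f'}$. Then $X_f\cong X_{f'}$.*

*Proof.* Give $x$ and $y$ weights 1 and 2. Let $P_k$ be the space of polynomials of weighted degree at most $k$, so that $S=P_{10}$.

The curve $B$ has five points outside $\mathbb C^2$. At each of them $x$ has a simple pole and $y$ has at most a double pole. The function $f_y$ has a pole of order exactly 8, because $B$ is transverse to the fibre at infinity.

A nonzero $h\in P_5$ does not vanish identically on $B$, and it has at most 25 zeros there. Hence
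$$\text{evaluation on }Z\text{ is injective on }P_5.\tag{6}$$

For $\xi\in P_{10}$ and $h\in P_4$, consider the form $\xi h\,dx/f_y^2$ on $B$. It is regular at infinity. Since $dx/f_y=-dy/f_x$, it has at most simple poles at the $p_r$ and no other poles. Its residue at $p_r$ is
$$-\frac{\xi h}{f_xf_{yy}}(p_r)=\frac{h(p_r)}{f_{yy}(p_r)}\,du_r(\xi).$$
Define
$$N_k=\big\{\big(h(p_r)/f_{yy}(p_r)\big)_r:\ h\in P_k\big\}\subset\mathbb C^{40}.$$
The residue theorem gives $N_4\subset N_f$. Since $\dim P_4=9$, (6) shows that $N_4=N_f$.

For $1\le k\le4$ we have
$$N_{k-1}=\{\nu\in N_k:\ (u_r\nu_r)_r\in N_k\}.$$
Indeed, suppose $h,h_1\in P_k$ and $xh=h_1$ on $Z$. By (6), $xh=h_1$ as polynomials, so $h\in P_{k-1}$. The other inclusion is clear.

Thus $N_f$ and the $u_r$ determine $N_2$ and the line $N_0$. Dividing $N_2$ coordinatewise by a generator of $N_0$ gives the subspace
$$P_2|_Z=\langle1,x,x^2,y\rangle|_Z\subset\mathbb C^{40}.$$
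This subspace is therefore the same for $f$ and $f'$. So $y(p'_r)=c\,y(p_r)+q(u_r)$ for a constant $c$ and a polynomial $q$ of degree at most 2. By (6) for $f'$, we have $c\ne0$.

The automorphism $(x,y)\mapsto(x,cy+q(x))$ of $\mathbb F_2$ preserves $U$ and carries $Z_f$ to $Z_{f'}$. By Lemma 2(c), it carries $B_f$ to $B_{f'}$. $\square$

## 4. The local variation of Hodge structure determines the surface

Let $\mathcal Y\to W$ be a smooth projective family of minimal surfaces with the same $K^2$ and $p_g$ as the $X_f$. A *matching* consists of:

- a nonempty connected set $T\subset U^\circ$, open in the classical topology;
- a holomorphic map $g:T\to W$;
- a flat family of morphisms of Hodge structures $\varphi_t:H^2(X_t,\mathbb Q)\to H^2(Y_{g(t)},\mathbb Q)$ that are bijective on $H^{2,0}$.

Write $Q_X,C_X$ and $Q_Y,C_Y$ for the tensors of the two families over $T$. Let $\varphi^\dagger$ be the adjoint of $\varphi$ for the cup products. It is also a flat morphism of Hodge structures.

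**Lemma 5.** *For any matching the following hold.*

(a) *There is a constant $\mu\ne0$ such that $\varphi^\dagger\varphi=\mu$ on $H^{2,0}(X_t)$, and*
$$Q_Y(\varphi\alpha,\varphi\beta)=\mu\,Q_X(\alpha,\beta),\qquad C_Y(\varphi\alpha,\varphi\beta)=\mu\,C_X(\alpha,\beta).$$

(b) *In types II–V, $\varphi_t$ identifies the canonical images of $X_t$ and $Y_{g(t)}$.*

*Proof.* (a) The operator $E=\varphi^\dagger\varphi$ is flat and self-adjoint, and it preserves $H^{2,0}$. Hence $Q_X(E\alpha,\beta)=Q_X(\alpha,E\beta)$. By (5),
$$(E\alpha)\cdot\beta=\alpha\cdot(E\beta)\quad\text{in }H^0(2K_{X_t}).$$
Taking $\alpha$ to be an eigenvector shows that $E$ is a scalar $\mu(t)$ on $H^{2,0}(X_t)$.

This scalar is continuous in $t$ and is an eigenvalue of the flat operator $E$, so it is constant. It is nonzero because $\mu\langle\alpha,\bar\alpha\rangle=\langle\varphi\alpha,\overline{\varphi\alpha}\rangle>0$ for $\alpha\ne0$. All derivatives of sections of $H^{2,0}$ lie in the flat subbundle $\ker(E-\mu)$. The two identities follow.

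(b) Identify the spaces of 2-forms by $\varphi_t$. By (2), (a) and (5),
$$I_2(Y_{g(t)})\subset\ker Q_Y=\ker Q_X=I_2(X_t).$$
The canonical image of $Y_{g(t)}$ is cut out by quadrics, by (H2). So it contains the canonical image of $X_t$. Both are irreducible surfaces, so they are equal. $\square$

**Proposition 6.** *Suppose $\mathcal Y\to W$ is the family $\{X_f\}$ over $U$. Then for every matching, $X_t\cong X_{g(t)}$ for all $t\in T$.*

*Proof.* Fix $f\in T$. We may shrink $T$ around $f$.

*Step 1: choice of coordinates.* Identify the 2-forms of both families with $R$. Then $\varphi_t$ induces a projective transformation of $\mathbb P(R^*)$, holomorphic in $t$.

This transformation is induced by an automorphism $\gamma_t$ of $\Sigma$, which can be chosen holomorphic in $t$. In types II–V this follows from Lemma 5(b). In type I it follows from the surjectivity of $\mathrm{Aut}(\mathbb F_2)\to\mathrm{PGL}_2$.

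The automorphisms $\gamma_t$ preserve the branch class, and they preserve $\sigma_\infty$ when $n=5$. Moving the branch curves of the second family by them, we replace that family by an isomorphic one for which $\varphi_t$ acts on $R$ as a scalar $\lambda(t)\ne0$.

The new polynomial $g(f)$ need not lie in $U$. It does lie in a translate of $U$ under the identity component $G$ of $\mathrm{Aut}(\Sigma)$. Indeed, $\mathrm{Aut}(\Sigma)$ is connected unless $\Sigma=\mathbb F_0$. In that case $\gamma_t$ can exchange the rulings only if $b=6$, and then $U$ was chosen invariant under the exchange.

So the conditions $\gamma f\in U^\circ$ and $\gamma g(f)\in U$ each define a nonempty Zariski open set of elements $\gamma\in G$. Apply one $\gamma$ satisfying both conditions to both families, and shrink $T$. We may now assume that $T\subset U^\circ$, $g(T)\subset U$, and
$$\varphi(h\omega)=h\omega'\quad(h\in R),$$
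where $\omega'=\lambda(t)\,dx\wedge dy/z$ on the second family.

*Step 2: comparison of the summands.* Let $p'_r$ and $u'_r$ be the critical points and values of the second family, regarded as functions on $T$. Put $c_r=\mu\,\epsilon_r(\omega)^2$ and $c'_r=\epsilon'_r(\omega')^2$. These numbers are nonzero.

Since $1,x\in R$, Theorem B applies to the pairs $(\omega,x\omega)$ and $(\omega',x\omega')$. Together with Lemma 5(a) and (3), it gives the following identities on $T_fU$:
$$\sum_rc_r(du_r)^3=\sum_rc'_r(du'_r)^3,\tag{7}$$
$$\sum_rc_r\,h(p_r)(du_r)^2=\sum_rc'_r\,h(p'_r)(du'_r)^2\qquad(h\in R).\tag{8}$$

Apply Lemma 1(b) to (7). After renumbering, $du'_r=\kappa_r\,du_r$ for scalars $\kappa_r$ with $c_r=c'_r\kappa_r^3$. By (8) and Lemma 1(a),
$$c_r\,h(p_r)=c'_r\kappa_r^2\,h(p'_r)\qquad(h\in R).$$
Taking $h=1$ gives $\kappa_r=1$ and $c_r=c'_r$. Hence
$$du_r=du'_r,\qquad h(p_r)=h(p'_r)\quad\text{for all }r\text{ and all }h\in R.\tag{9}$$

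*Step 3: conclusion.* Put $f'=g(f)$. In types II–V we have $x,y\in R$, so (9) says that $Z_f=Z_{f'}$. By Lemma 2(c), $X_f\cong X_{f'}$.

In type I, (9) gives $x(p_r)=x(p'_r)$. The forms $du'_r$ are the pullbacks under $dg$ of the corresponding forms on $T_{f'}U$. So every relation in $N_{f'}$ holds among the $du'_r$, and hence among the $du_r$. Thus $N_{f'}\subset N_f$. Both spaces have dimension 9, so they are equal, and Lemma 4 applies. $\square$

Let $M$ be the component of $\mathfrak M$ dominated by $U$.

**Corollary 7.** *The local period map $t\mapsto H^{2,0}(X_t)$ on $U$ has generic rank at least $\dim M$.*

*Proof.* Let $k$ be the generic rank. Choose a product of polydiscs $T=T_1\times T_2\subset U^\circ$, with $\dim T_1=k$, on which the period map factors through $T_1$. The map $g(t_1,t_2)=(t_1,0)$, together with parallel transport, is a matching. By Proposition 6, the moduli map $T\to M$ also factors through $T_1$. Its generic rank is $\dim M$, so $\dim M\le k$. $\square$

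## 5. Proof of Theorem A

By (H1), the given component $M$ is dominated by one of the spaces $U$.

We use the theorem of Cattani, Deligne and Kaplan [CDK]. It concerns a polarized integral variation of Hodge structure of weight 0 on a smooth algebraic variety. It says that the integral Hodge classes of norm at most a given bound form an algebraic variety, finite over the base.

**Lemma 8.** *Let $\mathcal Y\to W$ be as in §4, with $W$ smooth and quasi-projective, possibly disconnected. A very general $f\in U^\circ$ has the following property. Let $w\in W$, and let $\varphi:H^2(X_f,\mathbb Q)\to H^2(Y_w,\mathbb Q)$ be a morphism of Hodge structures that is bijective on $H^{2,0}$. Then $\varphi$ extends to a matching with $f\in T$ and $g(f)=w$.*

*Proof.* Apply [CDK] to the variation $\mathrm{Hom}(H^2(X_f),H^2(Y_w))$ on $U^\circ\times W$, for all norms and denominators. The triples $(f,w,\varphi)$ with $\varphi$ a morphism of rational Hodge structures form a countable union of algebraic varieties, and $\varphi$ is flat along each of them.

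Bijectivity on $H^{2,0}$ is a locally constant condition on these varieties. Indeed, the ranks of $\varphi$ on the spaces $H^{p,q}$ are lower semicontinuous and their sum is locally constant. Keep only the components on which $\varphi$ is bijective on $H^{2,0}$.

By generic smoothness and noetherian induction, each is a finite union of smooth locally closed pieces, each of which is either smooth over $U^\circ$ or does not dominate $U^\circ$. Remove from $U^\circ$ the closures of the images of the countably many non-dominant pieces.

For any remaining $f$, each triple $(f,w,\varphi)$ lies on a piece that is smooth over $U^\circ$. A local holomorphic section through the triple is the required matching. $\square$

Choose a dense subset $M^\circ\subset M$ that is Zariski open in $\mathfrak M$ and contained in the image of $U$. There is a smooth projective family over a smooth quasi-projective, possibly disconnected, base $W_1$ whose fibres are exactly the minimal surfaces with moduli point in $\mathfrak M\setminus M^\circ$. To obtain it, stratify the corresponding locus in the Hilbert scheme of 5-canonical models so that the minimal resolutions form families.

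Put $W=U\sqcup W_1$. Every surface in $\mathfrak M$ occurs in the resulting family over $W$.

*Proof of (2).* Let $f$ be very general in the sense of Lemma 8, and suppose $H^2_{\rm tr}(X_f,\mathbb Q)\cong H^2_{\rm tr}(Y_w,\mathbb Q)$ for some $w\in W$. Extend the isomorphism by zero on the Néron–Severi group. Lemma 8 gives a matching $(T,g,\varphi)$ with $g(f)=w$.

If $w\in U$, then $X_f\cong Y_w$ by Proposition 6. It remains to exclude $w\in W_1$.

Suppose $w\in W_1$, so that $g(T)\subset W_1$. Every $Y_{g(t)}$ has its moduli point in $M$. In type I this holds because $\mathfrak M=M$. In the other types it follows from Lemma 5(b) and (H2). So the holomorphic map $t\mapsto[Y_{g(t)}]$ takes values in $M\setminus M^\circ$, and its rank is less than $\dim M$.

Restrict to an open set on which this rank is constant. Along a connected fibre of the map, the surfaces $Y_{g(t)}$ are all isomorphic. In a flat trivialization, $H^{2,0}(Y_{g(t)})$ therefore takes only countably many values along that fibre, so it is constant there. By Lemma 5(a),
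$$H^{2,0}(X_t)=\varphi^\dagger H^{2,0}(Y_{g(t)})$$
is constant there too. So the period map of $\{X_t\}$ has rank less than $\dim M$ on an open set. This contradicts Corollary 7. $\square$

*Proof of (1).* The lattices $K^\perp$ form polarized variations of Hodge structure, by the Hodge index theorem. An isometry $K_{X_f}^\perp\to K_{Y_w}^\perp$ has a fixed norm in the lattice of homomorphisms, and being an isometry is preserved by parallel transport. By [CDK], the pairs $(f,w)$ admitting a Hodge isometry therefore form a Zariski closed subset of $U\times W$.

The pairs in this subset with $[X_f]\ne[Y_w]$ form a constructible set. Its image in $U$ is constructible, and by (2) it contains no very general point. Hence the image lies in a proper closed subset of $U$.

The image in $M$ of the complement of this closed subset contains a dense Zariski open set $M'$, which has the required property. $\square$

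## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[AEHK] H. Akaike, M. Enokizono, M. Hattori, Y. Koto, *Normal stable degenerations of Noether–Horikawa surfaces*, arXiv:2507.17633.

[B] D. Balduzzi, *Donagi–Markman cubic for Hitchin systems*, Math. Res. Lett. 13 (2006).

[CDK] E. Cattani, P. Deligne, A. Kaplan, *On the locus of Hodge classes*, J. Amer. Math. Soc. 8 (1995).

[CDT] D. Cox, R. Donagi, L. Tu, *Variational Torelli implies generic Torelli*, Invent. Math. 88 (1987).

[CFPR1] S. Coughlan, M. Franciosi, R. Pardini, S. Rollenske, *Degeneration of Hodge structures on I-surfaces*, arXiv:2209.07150.

[CFPR2] S. Coughlan, M. Franciosi, R. Pardini, S. Rollenske, *2-Gorenstein stable surfaces with $K_X^2=1$ and $\chi(X)=3$*, arXiv preprint, September 2024.

[DT] R. Donagi, L. Tu, *Generic Torelli for weighted hypersurfaces*, Math. Ann. 276 (1987).

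[FG] R. Friedman, P. Griffiths, *Limiting mixed Hodge structures associated to I-surfaces with simple elliptic singularities*, arXiv:2408.02062.

[Ha] N. Hayashi, *Counterexample to variational Torelli for some surfaces of geometric genus 2*, Kinosaki Algebraic Geometry Symposium, 2010.

[H1] E. Horikawa, *Algebraic surfaces of general type with small $c_1^2$, I*, Ann. of Math. 104 (1976).

[H2] E. Horikawa, *Algebraic surfaces of general type with small $c_1^2$, II*, Invent. Math. 37 (1976).

[K] J. B. Kruskal, *Three-way arrays: rank and uniqueness of trilinear decompositions, with application to arithmetic complexity and statistics*, Linear Algebra Appl. 18 (1977).

[PZ] G. Pearlstein, Z. Zhang, *A generic global Torelli theorem for certain Horikawa surfaces*, arXiv:1702.06204.

[RR] J. Rana, S. Rollenske, *Standard stable Horikawa surfaces*, arXiv:2211.12059.

[S] M.-H. Saito, *Weak global Torelli theorem for certain weighted projective hypersurfaces*, Duke Math. J. 53 (1986).

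[SB] N. I. Shepherd-Barron, *Generic Torelli and local Schottky theorems for Jacobian elliptic surfaces*, arXiv preprint, 2020.

[U] S. Usui, *Local Torelli theorem for some non-singular weighted complete intersections*, Proc. Intl. Symp. on Algebraic Geometry (Kyoto, 1977), 723–734.

[V] C. Voisin, *Schiffer variations and the generic Torelli theorem for hypersurfaces*, Compos. Math. 158 (2022).
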